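# The symmetry conjecture for small-dilatation pseudo-Anosov maps is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farb, Leininger and Margalit conjectured that every pseudo-Anosov map of small dilatation is the product of a periodic map and a map supported on a subsurface of bounded complexity. We disprove this. The complexity required can grow linearly in the genus, and it can tend to infinity even along sequences with the smallest known asymptotic dilatation.

## 1. Introduction

Let $S_g$ be the closed oriented surface of genus $g$, and let $\lambda(f)$ be the dilatation of a pseudo-Anosov class $f\in\operatorname{Mod}(S_g)$. Penner [P] showed that the least value of $\log\lambda(f)$ has order $1/g$. His examples are a rotation composed with three Dehn twists. Farb, Leininger and Margalit conjectured that all small-dilatation maps have this shape [M, Conjecture 10.14].

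**Symmetry conjecture.** *For every $P$ there is a $K$ such that every pseudo-Anosov $f\in\operatorname{Mod}(S_g)$ with $\lambda(f)^g\le P$ is a product $rh$, where $r$ has finite order and $h$ is supported on a subsurface $Y$ of complexity at most $K$.*

We measure complexity by $b_1(Y)$. For a connected proper subsurface this equals $1-\chi(Y)$.

**Previous results.** Farb, Leininger and Margalit [FLM] proved that, for fixed $P$, the mapping tori of these maps are Dehn fillings of finitely many manifolds. Hironaka [H3] extended Penner's examples to whole segments of fibered faces whose monodromies have the conjectured form. To my knowledge, no counterexample was known.

The smallest known limit of $\lambda(f)^g$ as $g\to\infty$ is $(3+\sqrt5)/2$. It was attained by Hironaka [H1], Aaber–Dunfield [AD] and Kin–Takasawa [KT], and is conjectured to be optimal [H2, Conjecture 1.1].

**New results.** Write $f_*$ for the action of $f$ on $H_1(S_g;\mathbb R)$, and put
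$$\rho(f)=\min\{\operatorname{rank}(f_*-r_*): r\in\operatorname{Mod}(S_g)\text{ has finite order}\}.$$
Note that $\rho(f^{-1})=\rho(f)$. If $h$ is supported on $Y$, then the image of $h_*-1$ lies in the image of $H_1(Y)$. Hence $f=rh$ forces $b_1(Y)\ge\rho(f)$.

**Theorem A.** *For all large $g\equiv7\pmod{10}$ there is a pseudo-Anosov $f_g\in\operatorname{Mod}(S_g)$ with*
$$\lambda(f_g)^g<3\qquad\text{and}\qquad\rho(f_g)\ge g/63.$$

**Theorem B.** *There are pseudo-Anosov classes $f_g\in\operatorname{Mod}(S_g)$, one for each large $g$, with*
$$\lambda(f_g)^g\to\frac{3+\sqrt5}{2}\qquad\text{and}\qquad\rho(f_g)\to\infty.$$

Since $\rho\le2g$, the order of growth in Theorem A is optimal. Theorem B disproves the conjecture for every $P>(3+\sqrt5)/2$. If [H2, Conjecture 1.1] holds, then for $P<(3+\sqrt5)/2$ only finitely many genera occur, so this range is optimal apart from its endpoint.

The theorems also rule out weaker forms of the conjecture. Suppose $f$ is a product of one periodic class, any number of Torelli classes, and classes supported on $Y_1,\dots,Y_n$. Subadditivity of rank gives $\sum b_1(Y_i)\ge\rho(f)$.

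**Method.** The main geometric idea comes from Baik–Kim–Wu [BKW], who build on [KS, BSW]. All fibers in a fibered cone are quotients of one periodic manifold. Their monodromies are induced by an abelian group acting on it, and this action spreads sets at most linearly. Large pieces of the periodic manifold therefore embed in the fibers.

In [BKW] this is used to bound translation lengths on sphere complexes. We use the embedded pieces to compute a signature of the monodromy and of its powers. We then show that no periodic map has nearly the same signatures.

## 2. A signature that is Lipschitz for rank

We use an averaged signature of Levine–Tristram type. Let $B$ be a bilinear form on a finite-dimensional real vector space $V$, extended bilinearly to $V\otimes\mathbb C$. Let $\sigma_B(\theta)$ be the signature of the Hermitian form
$$Q_\theta(x)=\operatorname{Re}\big(e^{-i\theta}B(x,\bar x)\big),$$
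and put
$$s(B)=\frac14\int_0^{2\pi}\sigma_B(\theta)\cos\theta\,d\theta.$$
For a mapping class $f$ of a closed oriented surface, put $s(f)=s(B_f)$. Here $B_f(x,y)=\langle f_*x,y\rangle$, and $\langle\,,\rangle$ is the intersection form.

**Lemma 1.**

(a) *If the image of a linear map $\phi:V'\to V$ has codimension $d$, then $|s(B)-s(\phi^*B)|\le d$. In particular, $|s(B)|\le\dim V$.*

(b) *For mapping classes $f,r$ and $\kappa\in\mathbb Z$,*
$$|s(f^\kappa)-s(r^\kappa)|\le2|\kappa|\operatorname{rank}(f_*-r_*).$$

*Proof.* The pullback of a Hermitian form has the same signature as its restriction to the image. Restriction to codimension $d$ changes the signature by at most $d$. Since $\int_0^{2\pi}|\cos\theta|\,d\theta=4$, part (a) follows.

The forms $B_{f^\kappa}$ and $B_{r^\kappa}$ agree on $\ker(f_*^\kappa-r_*^\kappa)$. This subspace has codimension at most $|\kappa|\operatorname{rank}(f_*-r_*)$. Applying (a) twice gives (b). ∎

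**Periodic maps.** We recall some classical facts; see [FM, Chapter 7] and [FK, §V.2]. A class of finite order $m\ge2$ is realized by a conformal automorphism $r$. Let the quotient surface have genus $g_0$ and $N$ branch points. Their local monodromies are nonzero elements $a_1,\dots,a_N\in\mathbb Z/m$ with $\sum a_i=0$.

Put $d_i=\gcd(a_i,m)$ and $e_i=m/d_i$. The $i$-th branch point has $d_i$ preimages, and $r^{a_i}$ rotates by $2\pi/e_i$ about each of them. The Riemann–Hurwitz formula reads
$$\frac{2g-2}{m}=2g_0-2+\sum_{i=1}^N\Big(1-\frac1{e_i}\Big).\tag{1}$$
For $g\ge2$, Wiman's bound gives $m\le4g+2$. The eigenspace of $r_*$ for a primitive $m$-th root of unity has dimension $2g_0-2+N$.

**Lemma 2.** *Suppose $m\nmid\kappa$. Then, up to a universal sign,*
$$s(r^\kappa)=\sum_i d_i\cot\frac{\pi u_i}{e_i},\tag{2}$$
*where the sum is over those $i$ for which $u_ia_i\equiv\kappa\pmod m$ has a solution $u_i$.*

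*Proof.* Let $H(x)=i\langle x,\bar x\rangle$. The eigenspaces $E_\varphi$ of $r_*^\kappa$, with eigenvalues $e^{i\varphi}$, are mutually orthogonal for $H$ and for $Q_\theta$. On $E_\varphi$ we have $Q_\theta=\sin(\varphi-\theta)H$. Integration gives
$$s(r^\kappa)=\sum_\varphi\operatorname{sign}(H|E_\varphi)\sin\varphi.$$

By the Hodge decomposition, this is, up to a universal sign, twice the imaginary part of the trace of $r^\kappa$ on holomorphic one-forms. The Eichler trace formula evaluates that trace as $1+\sum_z\varepsilon_z/(1-\varepsilon_z)$, where $z$ runs over the fixed points and $\varepsilon_z=e^{i\theta_z}$ is the rotation at $z$. Twice the imaginary part is $\sum_z\cot(\theta_z/2)$.

Finally, $r^\kappa$ fixes the points over the $i$-th branch point exactly when $u_i$ exists. The rotation angle there is $2\pi u_i/e_i$. ∎

We choose the sign convention for $\langle\,,\rangle$ so that (2) holds as written. We will use the inequality $|\cot x|\le1/|x|$ for $0<|x|\le\pi/2$.

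## 3. The fibered cone

Let $W$ be the exterior of the $(-2,3,8)$-pretzel link, known as the Whitehead sister. The following facts are from [AD]. For (W1) and (W2) see §2 of that paper, and for (W3) see also [KT].

**(W1)** The group $\pi_1W$ has two generators, and $\Gamma=H_1(W;\mathbb Z)=\mathbb Z^2$. Write $\alpha=(k,l)$ for the cohomology class $\alpha(y,q)=ky+lq$. The cone $|l|<k$ is a fibered cone. We call its primitive integral elements *fibered classes*. The fiber $F_\alpha$ of such a class has $\chi(F_\alpha)=-2k$.

**(W2)** The first homology groups of the two boundary tori inject into $\Gamma$, with images
$$\Lambda_1=\{(y,q):y\equiv2q\bmod5\},\qquad\Lambda_2=\{(y,q):y\equiv-2q\bmod5\}.$$
The genus of $F_\alpha$ is $k-2$ if $5\mid k^2+l^2$, and is $k$ otherwise.

**(W3)** Let $S_\alpha$ be $F_\alpha$ with its boundary capped by discs, and let $f_\alpha$ be the monodromy on $S_\alpha$. For large $k$, the class $f_\alpha$ is pseudo-Anosov, and $\lambda(f_\alpha)$ is the largest real root of
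$$t^{2k}-t^{k+l}-t^k-t^{k-l}+1.$$

By (W3), $\lambda(f_\alpha)^k=L(l/k)$, where $L(\tau)$ is the unique solution $L>1$ of
$$L+L^{-1}=1+L^\tau+L^{-\tau}.$$
The function $L$ is continuous on $(-1,1)$, with
$$L(0)=\frac{3+\sqrt5}2,\qquad L(1/2)=2.9655\ldots\tag{3}$$

**The periodic surface.** We use the description of fibers in [BKW, §2]. By Fried [F], all fibered classes in the cone are dual to cross-sections of one suspension flow. Lift this flow to the $\Gamma$-cover of $W$, and let $\Sigma$ be its space of flow lines.

Each component of the preimage of $F_\alpha$ meets every flow line exactly once, and its stabilizer is $\ker\alpha\subset\Gamma$. Thus $\Sigma$ is a connected oriented surface with a $\Gamma$-action, and for every fibered class $\alpha$:

- the quotient map $\Sigma\to\Sigma/\ker\alpha=F_\alpha$ is a covering;
- an element $\delta\in\Gamma$ induces the power $\alpha(\delta)$ of the monodromy.

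The second statement fixes our convention for the monodromy as opposed to its inverse.

**Lemma 3.** *Every eigenspace of $(f_\alpha)_*$ on $H_1(S_\alpha;\mathbb C)$ has dimension at most $2$.*

*Proof.* The space $H_1(F_\alpha;\mathbb C)$ is the first homology of an infinite cyclic cover of $W$. Since $\pi_1W$ has two generators, this module is a subquotient of $\mathbb C[t^{\pm1}]^2$. The ring is a principal ideal domain, so the module is generated by two elements. So is its quotient $H_1(S_\alpha;\mathbb C)$. On this finite-dimensional space, $t-\zeta$ therefore has cokernel, and hence kernel, of dimension at most $2$. ∎

## 4. Signatures of the monodromies

Call $w=(y,q)\in\mathbb Q^2$ *admissible* if $|y|<q$ and $w=w_0/b$, where $w_0\in\Gamma$ is primitive and $b\ge1$ is an integer. Define $c:\mathbb Q^2\to\{0,5\}$ by
$$c(w)=\begin{cases}5&\text{if }w\in\Lambda_1\cup\Lambda_2,\\0&\text{otherwise.}\end{cases}$$

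**Proposition 4.** *For each admissible $w=(y,q)$ there is a constant $C(w)$ such that every fibered class $\alpha=(k,l)$ with $\alpha(w)\in\mathbb Z$ satisfies*
$$\left|\,\pi\big|s\big(f_\alpha^{\alpha(w)}\big)\big|-\frac{c(w)k}{q}\right|\le C(w)\big(1+|\alpha(w)|\big).$$

*Proof.* All implied constants depend only on $w$.

*Step 1: coordinates.* Write $w_0=(y_0,q_0)$. The class $\alpha_0=(q_0,-y_0)$ is fibered, with $\ker\alpha_0=\mathbb Zw_0$ and $\chi(F_{\alpha_0})=-2q_0$. Fix $v\in\Gamma$ with $\alpha_0(v)=1$, so that $w_0,v$ is a basis of $\Gamma$. Put
$$\kappa=\alpha(w_0),\qquad n=\alpha(v),\qquad E=1+|\kappa|.$$
Then $\gcd(n,\kappa)=1$ and $b\mid\kappa$, and $\gamma=nw_0-\kappa v$ generates $\ker\alpha$. Since $(1,0)\in q_0v+\mathbb Zw_0$,
$$k=q_0n+O(E).\tag{4}$$
If $n\le C_1E$ for a constant $C_1$, then $k=O(E)$ and the proposition follows from $|s|\le2k$. So we may assume $n>C_1E$, with $C_1$ as large as needed.

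Since $\gcd(n,b)=1$, we can choose an integer $t$ with $b\mid1+tn$. Take $t=0$ if $b=1$. Then $\gcd(t,b)=1$, and
$$\delta=\frac{w_0+t\gamma}{b}\in\Gamma,\qquad\alpha(\delta)=\alpha(w).$$
Thus $\delta$ induces $A=f_\alpha^{\alpha(w)}$, and $w_0$ induces $A^b$.

*Step 2: long strips embed.* Lift a smooth map $F_{\alpha_0}\to\mathbb R/\mathbb Z$ classifying the cover $\Sigma\to F_{\alpha_0}$. This gives a proper function $\eta:\Sigma\to\mathbb R$ with $\eta(w_0\cdot x)=\eta(x)+1$. We arrange that the integers are regular values of $\eta$ and of $\eta|_{\partial\Sigma}$.

The function $\eta(v\cdot x)-\eta(x)$ is $w_0$-invariant, so its absolute value is bounded by a constant $c_0$.

For integers $j,z$, put $p=jt+zb$. Then
$$j\delta+z\gamma=\frac{j+pn}{b}\,w_0-\frac{p\kappa}{b}\,v.$$
If $|j|<b$ and $(j,z)\ne(0,0)$, then $p\ne0$. Such an element changes $\eta$ at every point by at least $(n-c_0|\kappa|)/b-1$ in absolute value. Set
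$$J=\Big\lfloor\frac{n-c_0|\kappa|}{b}\Big\rfloor-3,\qquad X=\eta^{-1}[0,J],\qquad X^+=\eta^{-1}[0,J+1].$$
It follows that the $b$ translates $(j\delta)\cdot X^+$, for $0\le j<b$, embed disjointly in $F_\alpha$. Let $X_j\subset X_j^+$ be the images of $(j\delta)\cdot X\subset(j\delta)\cdot X^+$, and let $Z=\bigsqcup_jX_j$.

*Step 3: the strips carry almost all the homology.* The strip $X$ consists of $J$ copies of $F_{\alpha_0}$, cut along a fixed one-manifold and glued in a row. By (4),
$$\chi(Z)=-2q_0bJ+O(1)=\chi(F_\alpha)+O(E).$$
The frontier of $Z$ has $O(1)$ components. Since $F_\alpha$ is connected, the complement of $Z$ also has $O(1)$ components. Hence $\dim H_2(F_\alpha,Z)=O(1)$. Also $H_0(F_\alpha,Z)=0$, so the Euler characteristic gives
$$\dim H_1(F_\alpha,Z)=O(E).$$

Thus the image of $V=H_1(Z;\mathbb R)$ has codimension $O(E)$ in $H_1(F_\alpha;\mathbb R)$, and also in its quotient $H_1(S_\alpha;\mathbb R)$. Let $B$ be the pullback of $B_A$ to $V$. Lemma 1(a) gives
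$$s(A)=s(B)+O(E).\tag{5}$$

*Step 4: the case $b\ge2$.* Here $w\notin\Gamma$, so $c(w)=0$. Write $V=\bigoplus V_j$ with $V_j=H_1(X_j;\mathbb R)$. We have $A(X_j)\subset X_{j+1}^+$, with indices modulo $b$. Therefore $B(V_j,V_{j'})=0$ unless $j'\equiv j+1\pmod b$.

Let $\zeta=e^{2\pi i/b}$. Multiplying each $V_j\otimes\mathbb C$ by $\zeta^j$ multiplies $B(x,\bar x)$ by $\zeta^{-1}$. So $\sigma_B$ has period $2\pi/b$, and $s(B)=0$. By (5), this case is proved.

*Step 5: the case $b=1$.* Now $B(x,x')$ is the intersection number of $w_0\cdot x$ and $x'$ in $X^+$. The strip $X^+$ also embeds in the connected surface $\Sigma/\mathbb Z(nw_0)$, whose Euler characteristic is $-2q_0n$. Cap off this surface, and let $R$ be the map of order $n$ induced on it by $w_0$. The argument of Step 3 applies again and gives
$$s(R)=s(B)+O(E).\tag{6}$$

The branch points of $R$ correspond to the boundary components of $F_{\alpha_0}$. Up to a common sign, a component of class $aw_0\in\Gamma$ has local monodromy $a$ modulo $n$.

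The components on the $j$-th boundary torus are parallel and coherently oriented. Their class generates $\Lambda_j\cap\mathbb Zw_0$, and their number is $[\mathbb Z:\alpha_0(\Lambda_j)]$. Since $\Lambda_j$ has index $5$, there are two possibilities.

- If $w_0\in\Lambda_j$, there are five components, all with the same $a=\pm1$. By (2) they contribute $\pm5\cot(\pi/n)=\pm5n/\pi+O(1)$ to $s(R)$.
- Otherwise there is one component, with $a=\pm5$. Any solution of $5u\equiv\pm1\pmod n$ has $u/n$ within $1/(5n)$ of a nonintegral multiple of $1/5$. The contribution is therefore $O(1)$.

The primitive vector $w_0$ cannot lie in $\Lambda_1\cap\Lambda_2=5\Gamma$. Hence $\pi|s(R)|=c(w)n+O(1)$. Combining this with (4), (5) and (6) completes the proof. ∎

## 5. Proof of Theorem A

For $f\in\operatorname{Mod}(S_g)$, put
$$\bar s(f)=\frac{\pi|s(f)|}{2g}.$$

**Proposition 5.** *Let $\epsilon>0$. For all large $g\equiv7\pmod{10}$, no finite-order $r\in\operatorname{Mod}(S_g)$ satisfies*
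$$\tfrac65+\epsilon\le\bar s(r)\le\tfrac43-\epsilon.$$

*Proof.* Otherwise there is a sequence of periodic maps with $g\to\infty$, $g\equiv7\pmod{10}$ and $\bar s(r)\to t\in(6/5,4/3)$. We use the notation of §2 and suppress the sequence index.

*The quotient has bounded complexity.* If $r$ has $\Phi$ fixed points, then (1) gives $\Phi(m-1)\le2g-2+2m$. For all $m\ge2$,
$$\pi\cot(\pi/m)\le\tfrac65(m-1).$$
This follows from $\cot x<1/x$ when $m\ge6$, and is checked directly when $m\le5$. By (2), we get $\bar s(r)\le\frac65(1+m/g)$.

Thus $m/g$ is bounded away from zero. By (1), $g_0$ and $N$ are bounded.

For each $i$ with $d_i=1$, let $u_i$ be an inverse of $a_i$ modulo $m$ with $|u_i|\le m/2$. Pass to a subsequence along which:

- $g_0$, $N$ and the set $\{i:d_i=1\}$ are constant;
- each $e_i$ is constant or tends to infinity;
- each $u_i$ is constant or tends to infinity in absolute value.

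Number the constant $u_i$ as $u_1,\dots,u_p$. By (2) and (1),
$$\frac{\pi s(r)}m\to U:=\sum_{i=1}^p\frac1{u_i},\qquad\frac{2g-2}m\to x:=2g_0-2+\sum_{i=1}^N\lim\Big(1-\frac1{e_i}\Big).$$
Wiman's bound gives $x\ge1/2$. Replacing $r$ by $r^{-1}$ if necessary, we have $t=U/x$. In particular, $0<x<U\le p$.

*There are four possible types.* We claim that $e_i\to\infty$ for some $i>p$. If not, multiply $\sum a_i=0$ by the constant $M=\prod_{i\le p}u_i\prod_{i>p}e_i$. This shows that $m$ divides the fixed nonzero integer $MU$, which is impossible as $m\to\infty$.

So at least $p+1$ branch points contribute $1$ each to $x$. Every other branch point contributes at least $1/2$. Since $x<p$, it follows that $g_0=0$, that exactly $p+1$ of the $e_i$ tend to infinity, and that there is at most one further branch point. Let $e$ be its order, with $e=1$ if it is absent. Then
$$x=p-1/e.$$

If $u_1=\dots=u_p=1$, then $t=pe/(pe-1)$. The condition $6/5<t<4/3$ forces $pe=5$.

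Otherwise $p-1/e<U\le p-1/2$. This forces $e=1$. It also forces exactly one of $u_1,\dots,u_p$ to differ from $1$, with value $u\ge2$. Then $t=1+1/(u(p-1))$, so $u(p-1)=4$.

*None of these types has genus $7$ modulo $10$.* Write $a=a_{p+1}$ for the monodromy at the remaining point of unbounded order, and let $d=\gcd(a,m)$.

Suppose first that $(p,e)=(1,5)$. Then $5\mid m$. Multiplying $\sum a_i=0$ by $5$ gives $5a\equiv-5\pmod m$, so $d\in\{1,5\}$. Formula (1) gives
$$2g=4m/5+1-d,$$
so $g$ is even.

In the other three cases, $e=1$ and $(u_1,\dots,u_p)=(1,\dots,1,u)$, with $(p,u)$ equal to $(5,1)$, $(3,2)$ or $(2,4)$. Multiplying $\sum a_i=0$ by $u$ gives $ua\equiv-5\pmod m$. Since $u$ is a unit modulo $m$, we get $d=\gcd(5,m)$. Formula (1) gives
$$2g=(p-1)(m-1)+1-d.$$

- If $p=5$, then $g$ is even.
- If $p=3$, then $m$ is odd because $2$ is a unit, and again $g$ is even.
- If $p=2$, then $2g=m-d$. When $d=5$ this gives $5\mid g$. When $d=1$ it gives $5\nmid2g+1$.

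Each conclusion contradicts $g\equiv7\pmod{10}$. ∎

*Proof of Theorem A.* For $g\equiv7\pmod{10}$, take
$$\alpha=(k,l)=\Big(g,\frac{g-1}2\Big),\qquad f_g=f_\alpha.$$
The class is primitive because $k-2l=1$. Since $k^2+l^2\equiv3\pmod5$, its fiber has genus $g$. By (W3) and (3), $f_g$ is pseudo-Anosov for large $g$, and $\lambda(f_g)^g\to L(1/2)<3$.

The vector $w=(-1,2)$ is admissible, lies in $\Lambda_1$, and has $\alpha(w)=-1$. Proposition 4 gives
$$\pi|s(f_g^{-1})|=5g/2+O(1),$$
so $\bar s(f_g^{-1})\to5/4$.

The distance from $5/4$ to the complement of $(6/5,4/3)$ is $1/20$. By Lemma 1(b) and Proposition 5,
$$\rho(f_g)=\rho(f_g^{-1})\ge\frac g\pi\Big(\frac1{20}-o(1)\Big).$$
Since $20\pi<63$, the theorem follows. ∎

## 6. Proof of Theorem B

We prove a stronger statement, which concerns a generic direction in the cone.

**Theorem 6.** *There is a dense $G_\delta$ set $T\subset(-1,1)$ with the following property. If $\alpha_j=(k_j,l_j)$ are fibered classes and $l_j/k_j\to\tau\in T$, then $\rho(f_{\alpha_j})\to\infty$.*

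The idea is that the signatures of the powers of $f_{\alpha_j}$ detect the lattices $\Lambda_1$ and $\Lambda_2$. A periodic map reproducing these signatures would need order divisible by $5k_j$, which exceeds Wiman's bound.

*Proof. Step 1: the set $T$.* Fix $x\in\mathbb Q$ and an integer $M\ge1$. We claim that the numbers $-y/q$, for admissible $(y,q)\in(x,1)+M\mathbb Z^2$, are dense in $(-1,1)$.

Let $b'$ be the denominator of $x$, and let $q\equiv1\pmod M$ be a large prime. For $y\in x+M\mathbb Z$, the integer $b'y$ is coprime to $b'$. Hence $(b'y,b'q)$ is primitive unless $q\mid b'y$. This excludes fewer than $2b'$ values of $y$ in $(-q,q)$. Letting $q\to\infty$ proves the claim.

For each integer $\nu\ge1$, the set
$$\bigcup_{\substack{w=(y,q)\text{ admissible}\\ w\in(x,1)+M\mathbb Z^2}}\Big\{\tau\in(-1,1):(1+C(w))\,q\,|y+q\tau|<1/\nu\Big\}$$
is therefore open and dense. Let $T$ be the set of irrational numbers that lie in these sets for all $x$, $M$ and $\nu$. By Baire's theorem, $T$ is a dense $G_\delta$.

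*Step 2: the periodic maps have bounded quotients.* Let $l_j/k_j\to\tau\in T$. Since $\tau$ is irrational, $k_j\to\infty$. Write $f_j=f_{\alpha_j}$, and let $g_j=k_j+O(1)$ be the genus.

Suppose the conclusion fails. After passing to a subsequence, there are periodic maps $r_j$ of orders $m_j$ and a constant $D$ with
$$\operatorname{rank}(f_{j*}-r_{j*})\le D.$$
Fix a nonprincipal ultrafilter on the indices $j$. Limits in $j$, and the phrase "almost all $j$", will refer to this ultrafilter.

By Lemma 3, every eigenspace of $r_{j*}$ has dimension at most $D+2$. Hence $2g_j\le(D+2)m_j$, and the branch data of $r_j$ satisfy $2g_0-2+N\le D+2$. So $g_0$ and $N$ are constant for almost all $j$. Each $e_i$ is either constant for almost all $j$ or tends to infinity. By (1) and Wiman's bound,
$$\mu:=\lim\frac{m_j}{k_j}\quad\text{is rational, and}\quad0<\mu\le4.\tag{7}$$

If $m_j=\mu k_j$ for almost all $j$, let $b$ be the denominator of $\mu$. Otherwise let $b=1$. In both cases $b\mid k_j$ for almost all $j$. For those $j$, the class $\alpha_j$ takes integer values on
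$$\Gamma'=\tfrac1b\mathbb Z\times\mathbb Z.$$

*Step 3: limiting signatures of the periodic maps.* For $w=(y,q)\in\Gamma'$,
$$\frac{\alpha_j(w)}{m_j}\to\frac{y+q\tau}{\mu}.$$
This limit is irrational when $q\ne0$. Consequently:

$(*)$ If $q\ne0$ and $e$ is a fixed nonzero integer, then $m_j\nmid e\,\alpha_j(w)$ for almost all $j$.

So when $q\ne0$, formula (2) applies to $r_j^{\alpha_j(w)}$, and branch points of constant order contribute nothing to it.

For each $i$ with $e_i\to\infty$, let $A_i$ be the set of $w\in\Gamma'$ for which some integer $u$, independent of $j$, satisfies
$$u\,a_i\equiv\alpha_j(w)\pmod{m_j}\quad\text{for almost all }j.$$
Here $a_i$ depends on $j$. Because $e_i\to\infty$, the integer $u=u_i(w)$ is unique. Thus $A_i$ is a subgroup and $u_i:A_i\to\mathbb Z$ is a homomorphism. By $(*)$, its kernel lies in the line $q=0$.

Let $q\ne0$, and consider the contribution of the $i$-th branch point to $\pi s(r_j^{\alpha_j(w)})/m_j$. If $w\in A_i$, this contribution is $(\pi/e_i)\cot(\pi u_i(w)/e_i)$, which tends to $1/u_i(w)$. If $w\notin A_i$, then either the congruence has no solution for almost all $j$, or its solution of least absolute value tends to infinity in absolute value. In both cases the contribution tends to zero. Therefore
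$$\lim\frac{\pi s\big(r_j^{\alpha_j(w)}\big)}{k_j}=\mu\sum_{i:\,w\in A_i}\frac1{u_i(w)}\qquad(q\ne0).\tag{8}$$

Let $I$ be the set of $i$ for which $A_i$ has rank two. For $i\in I$, the kernel of $u_i$ contains a nonzero vector $(y_i,0)$. This has two consequences.

1. We have $u_i(y,q)=c_iq$ for a nonzero rational number $c_i$.
2. The numbers $y_ik_j/m_j$ are integers for almost all $j$, and they converge to $y_i/\mu$. So $m_j=\mu k_j$ for almost all $j$. Hence $(\mu,0)\in\Gamma'$ and $\alpha_j(\mu,0)=m_j$, which gives $(\mu,0)\in A_i$.

Define a function on $\Gamma'$ by
$$G=\sum_{i\in I}\frac{\mu}{c_i}\,\mathbf 1_{A_i}.$$
The groups $A_i$ with $i\notin I$ lie in finitely many rational lines through the origin. For $w$ outside these lines and the line $q=0$, the limit (8) equals $G(w)/q$.

Each $A_i$ with $i\in I$ has finite index in $\Gamma'$. So we can choose an integer $M\ge1$ such that both $G$ and $c$ are invariant under translation by $M\mathbb Z^2$.

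*Step 4: comparison.* Let $w=(y,q)\in\Gamma'$ be admissible and outside the exceptional lines. Proposition 4 and Lemma 1(b) give
$$\left|\,\pi\big|s\big(r_j^{\alpha_j(w)}\big)\big|-\frac{c(w)k_j}q\right|\le\big(C(w)+2\pi D\big)\big(1+|\alpha_j(w)|\big).$$
Multiplying by $q/k_j$ and taking the limit, we obtain
$$\big|\,|G(w)|-c(w)\big|\le\big(C(w)+2\pi D\big)\,q\,|y+q\tau|.\tag{9}$$

Fix $x\in\frac1b\mathbb Z$. Since $\tau\in T$, there is a sequence of admissible vectors in $(x,1)+M\mathbb Z^2$ along which the right side of (9) tends to zero. Along this sequence $-y/q\to\tau$, so the vectors eventually avoid the exceptional rational lines. The left side of (9) is constant on the coset. Hence
$$|G(x,1)|=c(x,1)\qquad\text{for all }x\in\tfrac1b\mathbb Z.\tag{10}$$

Since $c(2,1)=5$, the set $I$ is nonempty. By Step 3, $G$ is then invariant under translation by $(\mu,0)\in\Gamma'$. Now (10) gives
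$$c(2+n\mu,1)=5\qquad\text{for every }n\in\mathbb Z.$$
So $2+n\mu$ is always an integer congruent to $\pm2$ modulo $5$. This forces $\mu\in5\mathbb Z$, contradicting (7). ∎

*Proof of Theorem B.* Fix $\tau\in T\cap(0,1)$. By the prime number theorem in arithmetic progressions, for all large $g$ we can choose a prime $l_g\nmid g$ so that $l_g/g\to\tau$, with $l_g\equiv g\pmod5$ whenever $5\nmid g$. Then $(g,l_g)$ is a fibered class and $5\nmid g^2+l_g^2$, so its fiber has genus $g$. By (W3) and Theorem 6, the monodromies satisfy
$$\lambda^g\to L(\tau),\qquad\rho\to\infty.$$

Now take $\tau_n\in T\cap(0,1)$ with $\tau_n\to0$. Choose $N_1<N_2<\cdots$ so that, for $g\ge N_n$, the monodromies for $\tau_n$ are pseudo-Anosov with $\rho\ge n$ and $|\lambda^g-L(\tau_n)|<1/n$. For $N_n\le g<N_{n+1}$, let $f_g$ be the genus $g$ monodromy for $\tau_n$. Then $\rho(f_g)\to\infty$ and
$$\lambda(f_g)^g\to L(0)=\frac{3+\sqrt5}2.\qquad∎$$
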